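# Stability of vacuum for the Boltzmann and Landau equations at the critical exponent γ = −2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical theory of a gas expanding into vacuum in ℝ³ requires the kinetic exponent to satisfy γ > −2. At γ = −2 the collision frequency is no longer integrable in time. We prove global well-posedness at this exponent for all nonnegative data that are small in a polynomially weighted Sobolev space. The result holds for the Boltzmann equation with any integrable angular kernel and for the Landau equation. No lower bound, analyticity or Gaussian structure is assumed. Every such solution scatters, and its scattering state is Gaussian in position for each velocity.

## 1. Introduction

We study
$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0\ge0,\qquad x,v\in\mathbb R^3. \tag{1}$$
Write $z=v-v_*$. We consider two collision operators.

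**(B)** The Boltzmann operator is
$$Q(f,u)=\iint |z|^\gamma b(\cos\theta)\,[f(v_*')u(v')-f(v_*)u(v)]\,d\sigma\,dv_*.$$
Here $v',v_*'=\frac12(v+v_*\pm|z|\sigma)$, $\cos\theta=\sigma\cdot z/|z|$, $b\ge0$, and $0<\int_{S^2}b\,d\sigma<\infty$.

**(L)** The Landau operator is
$$Q(f,u)=\nabla\cdot\int|z|^{\gamma+2}\Pi(z)\,[f(v_*)\nabla u(v)-u(v)\nabla f(v_*)]\,dv_*,$$
where $\Pi(z)$ is the orthogonal projection onto $z^\perp$.

### Previous results

For (B), global solutions near vacuum go back to Illner and Shinbrot [IS], who used the iteration of Kaniel and Shinbrot [KS]; see also [BT, AG]. Ampatzoglou, Gamba, Pavlović and Tasković [AGPT] treat every integrable $b$ and every $\gamma\in(-2,1]$, with ternary collisions allowed. Their bound on the time-integrated collision term contains the factor $1/(\gamma+2)$. A scattering theory in the short-range regime is developed in [BGGL].

For (L), stability of vacuum was proved by Luk [Lu] for $\gamma\in(-2,0)$ and by Chaturvedi [Ch] for hard potentials.

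For $\gamma\le-2$, collisions are not a perturbation of free transport, however small the data. Chaturvedi and Luk [CL] studied (L) with $\gamma=-3$, linearized at a traveling Maxwellian. The best nonlinear result is due to Li [Li]. It gives global existence and thermalization, with rates, for (L) with $\gamma\in[-3,-2]$. The data there have the form $\varepsilon\rho_0(v)F_0(x,v)$ with $\rho_0>0$. They are analytic in $v$ and are perturbed Gaussians in $x$. As explained in [Li], the energy estimate used there loses a derivative and does not close in finite regularity.

For (B), I know of no near-vacuum global well-posedness theorem with $\gamma\le-2$.

### Main result

**Theorem.** *Let $\gamma=-2$ and let $Q$ be (B) or (L). There are $\varepsilon_0,C>0$, depending only on the kernel, such that the following holds whenever $f_0\ge0$ and*
$$\varepsilon:=\|\langle x-v\rangle^2f_0\|_{H^{12}(\mathbb R^6)}+\|\langle x-v\rangle^{36}f_0\|_{L^2(\mathbb R^6)}\le\varepsilon_0. \tag{2}$$

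1. *Equation (1) has a global nonnegative classical solution. It is unique among nonnegative solutions for which the norm in (2), with $x-v$ replaced by $x-(1+t)v$, is locally bounded in time. For all $t,x,v$,*
$$\int f\,dv\le\frac{C\varepsilon}{(1+t)^3},\qquad \int\frac{f(t,x,v_*)}{|v-v_*|^2}\,dv_*\le\int\frac{|\nabla_vf|^2}{f}\,dv\le\frac{C\varepsilon}{1+t}.$$

2. *For every $v$ there are $\rho(v)\ge0$, $\bar x(v)\in\mathbb R^3$ and $\Theta(v)>0$ such that, in $L^1(\langle x\rangle^2dx)$ as $t\to\infty$,*
$$f(t,x+tv,v)\longrightarrow f_\infty(x,v)=\frac{\rho(v)}{(2\pi\Theta(v))^{3/2}}\exp\Big(-\frac{|x-\bar x(v)|^2}{2\Theta(v)}\Big).$$

3. *For every $v$ and for $\psi(V)=1,V_i,|V|^2$,*
$$\Big|\int(f_\infty-f_0)(x,v)\,\psi(v-x)\,dx\Big|\le C\varepsilon^2.$$

The theorem covers a full neighborhood of vacuum, including compactly supported data. To my knowledge it is the first such result for either equation at any $\gamma\le-2$.

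The effect of collisions is not perturbative. If $f_0=\lambda F$ with $0\le F\in C_c^\infty$ and $\lambda\to0$, then $f_\infty(\cdot,v)/\lambda$ tends to the Gaussian with the moments of $F(\cdot,v)$, rather than to $F(\cdot,v)$.

We do not treat $\gamma<-2$ or non-integrable $b$, and we give no rate in part 2.

### Method

The proof in [AGPT] follows the free characteristics, bounds the collision frequency by a convolution estimate, and controls the solution with a supersolution. At the endpoint we use an energy method with two main ingredients.

First, Hardy's inequality bounds the collision frequency by the Fisher information. We show that the monotonicity theorems of [GS, ISV] survive the transport term up to integrable errors, even where the solution vanishes.

Second, for (L), a supersolution is built from the solution itself and serves as an energy weight. This gives a top-order estimate with a small growth rate and no loss of derivatives.

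## 2. Reduction and notation

Set
$$f(t,x,v)=g(\tau,X,V),\qquad \tau=\log(1+t),\quad X=\frac{x}{1+t},\quad V=(1+t)v-x. \tag{3}$$
This classical change of variables makes the traveling Maxwellian $e^{-|x-(1+t)v|^2}$ stationary; compare [HL, Li].

The free transport operator becomes $(1+t)^{-1}(\partial_\tau+e^{-\tau}V\cdot\nabla_X)$. The operator $Q$ acquires the factor $(1+t)^{-3-\gamma}=(1+t)^{-1}$. We rename $(\tau,X,V)$ as $(t,x,v)$ until the end of Section 8. Then (1) becomes
$$\mathcal Tg=Q(g,g),\qquad\mathcal T=\partial_t+e^{-t}v\cdot\nabla_x. \tag{4}$$

The norm in (2) is equivalent to $\|g_0\|_Y$, where
$$\|g\|_Y=\|\langle v\rangle^2g\|_{H^{12}(\mathbb R^6)}+\|\langle v\rangle^{36}g\|_{L^2(\mathbb R^6)}.$$
Weighted interpolation gives $\|\langle v\rangle^{3(12-k)}g\|_{H^k}\lesssim\|g\|_Y$ for $0\le k\le12$. By Sobolev embedding,
$$\begin{aligned}\sup_x\|\langle v\rangle^{3(10-|\alpha|)}\partial^\alpha g\|_{L^2_v}&\lesssim\|g\|_Y&&(|\alpha|\le9),\\ \sup_{x,v}\langle v\rangle^{15}|\partial^\alpha g|&\lesssim\|g\|_Y&&(|\alpha|\le3).\end{aligned} \tag{5}$$
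Here $\partial^\alpha$ is a derivative in $(x,v)$, while $\nabla$ means $\nabla_v$.

For functions of $v$, let $(\cdot,\cdot)$ be the $L^2$ product, and put
$$w=\langle v\rangle^{-4},\qquad\|u\|_j=\|\langle v\rangle^2u\|_{H^j(\mathbb R^3)},\qquad\nu[u]=|\cdot|^{-2}*u.$$
Thus $\|u\|_0^2=\int u^2/w$ and $\|u\|_{L^1}\lesssim\|u\|_0$. For $u\ge0$ put
$$I(u)=\int\frac{|\nabla u|^2}{u}=4\int|\nabla\sqrt u|^2,\qquad N(u)=I(u)+\int u,$$
with $0/0=0$. The Hardy and Sobolev inequalities for $\sqrt u$ give
$$\|\nu[u]\|_{L^\infty}\le I(u),\qquad\|u\|_{L^p}\lesssim N(u)\quad(1\le p\le3). \tag{6}$$

In case (B) we may assume that $b$ is supported in $\theta\le\pi/2$, since symmetrization does not change $Q(g,g)$. Then
$$Q(f,u)=Q^+(f,u)-\|b\|_{L^1}\nu[f]u.$$
In case (L),
$$Q(f,u)=A[f]:\nabla^2u+2\nu[f]u=\nabla\cdot(A[f]\nabla u-B[f]u),$$
where $A[f]=\Pi*f$ and $B[f]=\nabla\cdot A[f]=-2(z/|z|^2)*f$. By translation invariance, both operators obey the Leibniz rule in $v$ as well as in $x$.

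## 3. Estimates in the velocity variable

The first lemma collects convolution inequalities in the spirit of [ACG].

**Lemma 1.** *Let $Z(f,u)$ denote either $Q^+(f,u)$ or $\nu[f]u$. For $g\ge0$ and $n\ge0$,*
$$\|Z(g,h)\|_0+\|Z(h,g)\|_0\lesssim N(g)\|h\|_0,\qquad\|\langle v\rangle^nZ(g,g)\|_{L^2}\lesssim_nN(g)\|\langle v\rangle^ng\|_{L^2}. \tag{7}$$
*For arbitrary $f,u$,*
$$\|Z(f,u)\|_0+\|Z(u,f)\|_0\lesssim\|f\|_0^{1/4}\|f\|_1^{3/4}\|u\|_0. \tag{8}$$

*Proof.* We have $(Q^+(f,u),\varphi)=\iiint|z|^{-2}b\,f(v_*)u(v)\varphi(v')$. For $\nu[f]u$ the argument is the same, with $v'=v$.

In polar coordinates about $v_*$, the point $v'$ has radius $|z|\cos(\theta/2)$ and makes the angle $\theta/2$ with $z$. This gives the usual change of variables
$$\iint b\,|z|^{-p}\psi(v')\,d\sigma\,dv=\Big(\int b\cos^{p-3}\tfrac\theta2\,d\sigma\Big)\int|z|^{-p}\psi(v)\,dv,\qquad p=0,2.$$
By Hölder's inequality, for conjugate exponents $r,r'$,
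$$|(Z(f,u),\varphi)|\lesssim\Big(\int\nu[|f|]\,|u|^r\Big)^{1/r}\Big(\int\nu[|f|]\,|\varphi|^{r'}\Big)^{1/r'}. \tag{9}$$
Take $r=2$, or take $r=5/2$ and use $\|\nu[|f|]\|_{L^6}\lesssim\|f\|_{L^2}$. This gives
$$\|Z(f,u)\|_{L^2}\lesssim\min\{\|\nu[|f|]\|_{L^\infty}\|u\|_{L^2},\ \|f\|_{L^2}\|u\|_{L^3}\}.$$
Together with (6) and $\langle v'\rangle^n\lesssim\langle v\rangle^n+\langle v_*\rangle^n$, this proves the second bound in (7).

Since $\langle v'\rangle^2\lesssim|z|^2+\min(\langle v\rangle^2,\langle v_*\rangle^2)$, we also get
$$\|Z(f,u)\|_0\lesssim\|f\|_{L^1}\|u\|_{L^2}+\min\{\|\nu[|f|]\|_{L^\infty}\|u\|_0,\ \|f\|_0\|u\|_{L^3}\}.$$
The first bound in (7) follows from (6). For (8), use
$$\|\nu[|f|]\|_{L^\infty}+\|f\|_{L^1\cap L^3}\lesssim\|f\|_{L^1\cap L^4}\lesssim\|f\|_0^{1/4}\|f\|_1^{3/4}.\qquad\blacksquare$$

Since $|\nabla^j\Pi(z)|\lesssim|z|^{-j}$,
$$\|A[f]\|_{W^{1,\infty}}\lesssim\|f\|_0,\qquad|\nabla^2A[f]|\lesssim\nu[|f|]. \tag{10}$$
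Hence both operators satisfy
$$\|Q(f,u)\|_j\lesssim\|f\|_j\|u\|_{j+2}. \tag{11}$$

The next lemma uses the Cauchy–Schwarz argument familiar from degenerate parabolic equations and relative entropy estimates.

**Lemma 2.** *In case (L), let $g\ge0$ and $\Omega>0$, and put*
$$\varphi=h/\Omega,\qquad y=\int h^2/\Omega,\qquad D=\int\Omega\,A[g]\nabla\varphi\cdot\nabla\varphi.$$
*Then, for smooth functions with enough decay,*
$$2(Q(g,h),\varphi)=-2D+(Q(g,\Omega),\varphi^2), \tag{12}$$
$$|(A[f]:\nabla^2u,\varphi)|\lesssim\Big(\int\frac{f^2}g\Big)^{1/2}\big(D+\|\nu[g]\|_{L^\infty}y\big)^{1/2}\Big(\int\frac{|\nabla u|^2}\Omega\Big)^{1/2}. \tag{13}$$

*Proof.* For (12), insert $h=\Omega\varphi$ in the divergence form and integrate both pairings by parts.

For (13), the pairing equals $-\int\nabla\varphi\cdot A[f]\nabla u-\int\varphi B[f]\cdot\nabla u$. Cauchy–Schwarz in $v_*$ gives
$$|A[f]\xi|^2\le\Big(\int f^2/g\Big)\,A[g]\xi\cdot\xi,\qquad|B[f]|^2\le4\Big(\int f^2/g\Big)\,\nu[g].$$
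Now apply Cauchy–Schwarz in $v$. ∎

For a nonnegative function of one variable, Taylor's formula gives Glaeser's inequality
$$|u'(0)|^2\lesssim u(0)\|u\|_{C^2[-1,1]}\lesssim u(0)\|u\|_{W^{3,1}(-1,1)}.$$
Thus, for $g\ge0$ and any first derivative $\partial$ in $x$ or $v$,
$$\sup_x\int\frac{|\partial g|^2}{g}\,dv\lesssim\sup_x\sum_{|\alpha|\le3}\|\partial^\alpha g\|_0. \tag{14}$$

The next lemma replaces a lower bound on the solution. It improves the trivial bound $\eta^{-1}$ by a power of $\eta$.

**Lemma 3.** *Let $u\ge0$, $\|\langle v\rangle^6u\|_{H^4}\le P$, $0<\eta\le P$, and $G=u+\eta w$. Then*
$$\int\frac{|\nabla u|^2+|\nabla^2u|^2+|\nabla G|^2+|\nabla^2G|^2}{G}\lesssim\eta^{-2/3}P^{5/3}.$$

*Proof.* By homogeneity take $P=1$. The derivatives of $\eta w$ contribute $O(\eta)$, so it suffices to treat those of $u$. The set $\{u>\eta^{2/3}\}$ contributes $O(\eta^{-2/3})$.

On its complement, Glaeser's inequality gives $|\partial_iu|\le r:=C\eta^{1/3}$. Let $T(s)=\max(-r,\min(s,r))$. Then
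$$\int_{|\partial_iu|\le r}\langle v\rangle^4|\nabla\partial_iu|^2=\int\langle v\rangle^4\nabla[T(\partial_iu)]\cdot\nabla\partial_iu=-\int T(\partial_iu)\,\nabla\cdot(\langle v\rangle^4\nabla\partial_iu)\lesssim r.$$
We used $\|\langle v\rangle^4\nabla^ju\|_{L^1}\lesssim1$ for $j\le3$. The same bound gives $\int_{|\partial_iu|\le r}\langle v\rangle^4|\partial_iu|^2\lesssim r$. Since $1/G\le\langle v\rangle^4/\eta$, the complement contributes $O(r/\eta)=O(\eta^{-2/3})$. ∎

For $G>0$, the derivative of the Fisher information is
$$I'(G)R=\int(2\xi\cdot\nabla R-|\xi|^2R),\qquad\xi=\nabla\log G.$$
We use the following published result.

**Fisher monotonicity [GS, ISV].** *In dimension three with $\gamma=-2$, in both cases (B) and (L), every smooth, positive, rapidly decaying $F$ satisfies $I'(F)Q(F,F)\le0$.*

This is the differential form of the theorems in those papers. For (L), see [GS, Theorem 1.1], which allows $|\gamma|\le\sqrt{19}$. For (B), [ISV, Theorem 1.2] allows $|\gamma|\le2\sqrt{\Lambda_b}$, and the same paper proves $\Lambda_b\ge d-2=1$ for every angular kernel.

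**Lemma 4.** *In the setting of Lemma 3,*
$$I'(G)Q(G,G)\le0,\qquad|I'(G)R|\lesssim(P/\eta)^{5/6}\|R\|_1,\qquad I(u)\le I(G)+C\eta^{1/6}P^{5/6}.$$

*Proof.* The function $G$ is comparable to $w$, and $\xi$ and $\nabla\xi$ are bounded.

Let $G_n=e^{-\langle v\rangle/n}(G*\chi_n)$, where $\chi_n$ is a standard mollifier. Then $\|G_n-G\|_3\to0$, and $\nabla\log G_n\to\xi$ pointwise and boundedly. By (11), $Q(G_n,G_n)\to Q(G,G)$ in $W^{1,1}$. So the first inequality follows from Fisher monotonicity for $G_n$.

Since $|\xi|^2=\Delta G/G-\nabla\cdot\xi$, integration by parts gives
$$I'(G)R=\int\frac{\nabla G\cdot\nabla R-R\,\Delta G}{G}.$$
Cauchy–Schwarz, Lemma 3 and $G\ge\eta w$ give the second inequality.

Taking $R=w$, we get $|\frac d{ds}I(u+sw)|\lesssim(P/s)^{5/6}$. Integrate over $0<s<\eta$ and use Fatou's lemma to get the third inequality. ∎

## 4. Local theory

Write $[g]_k=\|\langle v\rangle^2g\|_{H^k(\mathbb R^6)}$. Call a nonnegative solution of (4) *regular* if $\langle v\rangle^ng$ is $C^1$ in time with values in $H^k$, for all $n$ and $k$.

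**Lemma 5.** *Every $0\le g_0\in C_c^\infty$ generates a regular solution, which continues as long as $\|g(t)\|_Y$ stays bounded. Any two nonnegative solutions that are bounded in $Y$ satisfy*
$$\tfrac d{dt}[g-\tilde g]_0^2\lesssim(\|g\|_Y+\|\tilde g\|_Y)\,[g-\tilde g]_0^2. \tag{15}$$

*Proof.* This is the standard energy method; compare [HST]. For $f\ge0$ and $k\ge12$ we claim
$$\sum_{|\alpha|\le k}\iint\partial^\alpha Q(f,u)\,\frac{\partial^\alpha u}{w}\lesssim\big([f]_{k-1}[u]_k+[f]_k[u]_{k-1}\big)[u]_k.$$
By (8), the Leibniz rule and Sobolev embedding in $x$, the norm $[Z(f,u)]_k$ is bounded by the expression in parentheses. This settles (B). In case (L), use (12) when no derivative falls on $f$. Use (13), (14) and (8) when one does, and (11) when at least two do.

Now iterate the linear equations
$$\mathcal Tg^{m+1}=Q(g^m,g^{m+1})\quad\text{in case (L)},$$
$$\mathcal Tg^{m+1}+\|b\|_{L^1}\nu[g^m]g^{m+1}=Q^+(g^m,g^m)\quad\text{in case (B)}.$$
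The first is solved by vanishing viscosity and the second along characteristics. Both preserve nonnegativity. The estimates above bound the iterates in $[\cdot]_k$ on a short interval.

For differences, write $Q(f,u)-Q(\tilde f,\tilde u)=Q(f,u-\tilde u)+Q(f-\tilde f,\tilde u)$, and likewise for $Z$. Then (8), (11) and (12) give contraction in $[\cdot]_0$, and also (15).

The solution satisfies $\frac d{dt}[g]_k^2\lesssim[g]_{k-1}[g]_k^2$, up to equivalence of norms. So all these norms stay finite while $[g]_{12}$ is bounded.

Finally, the proof of the second bound in (7) applies with $W_R=\langle v\rangle/(1+\langle v\rangle/R)$ in place of $\langle v\rangle$, and (12) applies with $\Omega=W_R^{-2n}$. The constants are uniform in $R$. Letting $R\to\infty$ propagates every weighted $L^2$ norm. Interpolation shows that $g$ is regular. ∎

## 5. Slow growth keeps the Fisher information small

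**Proposition A.** *There is $C_1$ with the following property. If $0<a\le1$ and a regular solution satisfies $\|g(t)\|_Y\le ae^{t/100}$ on $[0,T]$, then $N(g(t,x,\cdot))\le C_1a$ for all $t\le T$ and all $x$.*

*Proof.* Fix $x$. By (5), $\|\langle v\rangle^6g\|_{H^4_v}\le P:=Cae^{t/100}$. Put $\eta=ae^{-t/2}$ and $G=g+\eta w$. Then $\partial_tG=Q(G,G)+R$, where
$$R=-e^{-t}v\cdot\nabla_xg+\eta'w-\eta Q(g,w)-\eta Q(w,G). \tag{16}$$
By (5) and (11), $\|R\|_1\lesssim ae^{-0.49t}$. Also $(P/\eta)^{5/6}\lesssim e^{0.425t}$. Lemma 4 gives
$$\tfrac d{dt}I(G)\le Cae^{-0.065t}.$$
Lemma 3 gives $I(G(0))\lesssim a$. Hence $I(G(t))\lesssim a$, and the last inequality of Lemma 4 gives $I(g)\lesssim a$.

Collisions conserve mass, so $|\frac d{dt}\int g\,dv|\lesssim ae^{-0.99t}$. This bounds the mass. ∎

## 6. Small Fisher information gives slow growth

**Proposition B.** *There are $\delta\in(0,1)$ and $C_2\ge1$ with the following property. If a regular solution satisfies*
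$$\sup_xN(g(t,x,\cdot))\le\delta,\qquad\|g(t)\|_Y\le e^{t/100}\qquad(0\le t\le T), \tag{17}$$
*then $\|g(t)\|_Y\le C_2\|g_0\|_Ye^{t/100}$ on $[0,T]$.*

*Proof.* Put $\varepsilon=\|g_0\|_Y\le1$. Constants $C$, and those implicit in $\lesssim$, are independent of $\delta$, $T$ and $g$.

A *slow function* is a function $K(t)=C_\delta e^{C\delta t}\ge1$, in which only the prefactor $C_\delta$ may depend on $\delta$. The letter $K$ denotes slow functions and may change from line to line. By Gronwall's lemma, if $y'\le C\delta y+K$ and $y(0)\le C_\delta$, then $y$ is bounded by a slow function.

It suffices to prove $\|g\|_Y\le K\varepsilon$ for small $\delta$, and then to fix $\delta$ with $C\delta\le1/100$.

### Step 1. Weights

We have
$$\int\mathcal T(\langle v\rangle^{2n}g^2)\,dv\le C_n\delta\int\langle v\rangle^{2n}g^2\,dv.$$
For (B) this follows from (7). For (L) it follows from (12) and
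$$|Q(g,\langle v\rangle^{-2n})|\le C_n\delta\langle v\rangle^{-2n}. \tag{18}$$
For $n=36$, integrate in $x$. For $n=12$, fix $x$; the transport term is $O(1)$ by (5) and (17). We obtain
$$\|\langle v\rangle^{36}g\|_{L^2_{x,v}}\le K\varepsilon,\qquad\sup_x\|\langle v\rangle^{12}g\|_{L^2_v}\le K. \tag{19}$$

### Step 2. The differentiated equation

A derivative has *type* $p=(i,j)$ if it contains $i$ derivatives in $x$ and $j$ in $v$. Put $|p|=i+j$. For $q=(i',j')$, write $q\prec p$ if $q\ne p$, $i'\le i$ and $|q|\le|p|$. Define
$$e_p(t,x)=\sum_{\alpha\text{ of type }p}\|\partial^\alpha g\|_0^2,\qquad R_p=\sum_{\substack{q,r\prec p\\|q|+|r|\le|p|+2}}e_qe_r.$$

Call $p$ *exceptional* if we are in case (L) and $p=(i,0)$ with $i\ge1$.

In this step we use two auxiliary bounds. Step 3 proves each of them before it is needed.

* For $p\ne(0,1)$ we use $\sup_xe_{(0,1)}\le K$.
* For exceptional $p$ we use $\sup_x\|\langle v\rangle^6g\|_{H^4_v}\le P(t)$, where $P$ is a fixed slow function.

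For non-exceptional $p$ let $\Omega=w$. For exceptional $p$ let
$$\Omega=g+\eta w,\qquad\eta(t)=\delta^6P(t)^{-5}.$$
In case (L), both weights are supersolutions:
$$\mathcal T\Omega\ge Q(g,\Omega)-C\delta\,\Omega. \tag{20}$$
For $w$ this is (18). For the second weight, $\mathcal T\Omega-Q(g,\Omega)=\eta'w-\eta Q(g,w)$, and $|\eta'|\le C\delta\eta$.

Put $y_p=\sum_{\alpha\text{ of type }p}\int|\partial^\alpha g|^2/\Omega\,dv$. Since $w/K\le\Omega\le Kw$, we have $e_p/K\le y_p\le Ke_p$. For non-exceptional types, $y_p=e_p$.

**Claim.** For $1\le|p|\le12$,
$$\sum_{\alpha\text{ of type }p}\int\mathcal T\Big(\frac{|\partial^\alpha g|^2}\Omega\Big)dv\le C\delta y_p+K(R_p+S_p)+Ce^{-t}\big(e_p+e_{(i+1,j-1)}\big). \tag{21}$$
The last term is absent if $j=0$. We set $S_p=0$, except in case (L) with $i\ge1$ and $p\ne(1,0)$, where
$$S_p=\min\big\{e_{(1,0)}e_{(i-1,j+2)},\ J\,e_{(i-1,j+1)}\big\},\qquad J=\int\frac{|\nabla_xg|^2}g\,dv.$$

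To prove the claim, let $h=\partial^\alpha g$ and $\varphi=h/\Omega$. Then
$$\int\mathcal T(h^2/\Omega)\,dv=2(\mathcal Th,\varphi)-(\mathcal T\Omega,\varphi^2),$$
$$\mathcal Th=Q(g,h)+\sum_{0<\beta\le\alpha}\binom\alpha\beta Q(\partial^\beta g,\partial^{\alpha-\beta}g)+[\mathcal T,\partial^\alpha]g.$$

The commutator is $e^{-t}$ times a combination of derivatives of type $(i+1,j-1)$. It gives the last term of (21).

The terms $Q(g,h)$ and $\mathcal T\Omega$ contribute at most $C\delta y_p$ in case (B), by (7). In case (L) they contribute at most $-2D+C\delta y_p$, by (12) and (20). Every occurrence of $D$ below is absorbed by this negative term, using Young's inequality.

Write $f=\partial^\beta g$ and $u=\partial^{\alpha-\beta}g$. The following cases exhaust the remaining terms.

**(a) The term $Q(h,g)$ for exceptional $p$.** This is the main term. Split $h=h_1+h_2$, with $h_1=g\varphi$ and $h_2=\eta w\varphi$.

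We have $\int h_1^2/g\le y_p$ and $\int|\nabla g|^2/\Omega\le I(g)\le\delta$. So (13) gives
$$|(A[h_1]:\nabla^2g,\varphi)|\lesssim(\delta y_p)^{1/2}(D+\delta y_p)^{1/2}.$$
By symmetry and (6),
$$|(\nu[h_1]g,\varphi)|\le\iint|z|^{-2}g(v)g(v_*)|\varphi(v)\varphi(v_*)|\le\int\nu[g]\,g\varphi^2\le\delta y_p.$$
Next, $\|h_2\|_0^2\le\eta y_p$. By (10) and Lemma 3,
$$|(A[h_2]:\nabla^2g,\varphi)|\lesssim\eta^{1/2}\Big(\int\frac{|\nabla^2g|^2}\Omega\Big)^{1/2}y_p\lesssim\eta^{1/6}P^{5/6}y_p=\delta y_p.$$
Finally,
$$|(\nu[h_2]g,\varphi)|\le\|\nu[h_2]\|_{L^6}\|\sqrt g\|_{L^3}\|\sqrt g\,\varphi\|_{L^2}\lesssim(\eta\delta)^{1/2}y_p\le\delta y_p.$$

**(b) The terms $Z(h,g)$ for non-exceptional $p$.** These contribute at most $C\delta y_p$, by (7).

**(c) The terms $Z(f,u)$ with $0<\beta<\alpha$.** Suppose first that $f$ does not have type $(i,j-1)$. Then $f$, $\nabla f$ and $u$ all have types $\prec p$. By (8), the contribution is at most $K(y_pR_p)^{1/2}\le\delta y_p+KR_p$.

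If $f$ has type $(i,j-1)$, then $\Omega=w$ and $u$ has type $(0,1)$. By (8) and Young's inequality, the contribution is at most
$$Cy_p^{1/2}\|f\|_0^{1/4}\big(\|f\|_0+y_p^{1/2}\big)^{3/4}\|u\|_0\le\delta y_p+C_\delta\|f\|_0^2\|u\|_0^2(1+\|u\|_0^6)\le\delta y_p+KR_p.$$

This completes case (B). In case (L), it remains to treat the terms $A[f]:\nabla^2u$ not covered by (a).

**(d) $\beta$ has type $(0,1)$ or $(0,2)$.** Here $\Omega=w$. For type $(0,1)$, we have $\int f^2/g\le\delta$, and $\nabla u$ has type $p$. So (13) gives the bound $C(\delta y_p)^{1/2}(D+\delta y_p)^{1/2}$. For type $(0,2)$, (10) and (6) give $|A[f]|\lesssim\delta$, and $\nabla^2u$ has type $p$. The contribution is at most $C\delta y_p$.

**(e) $\beta$ has type $(1,0)$.** By (10), the contribution is at most $K(y_p\,e_{(1,0)}e_{(i-1,j+2)})^{1/2}$. By (13), it is also at most $K(J\,e_{(i-1,j+1)})^{1/2}(D+\delta y_p)^{1/2}$. These two bounds give $S_p$.

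**(f) All other $\beta$.** Either $|\beta|\ge3$, or $|\beta|=2$ and $\beta$ contains an $x$-derivative. In both cases $\nabla^2u$ has type $\prec p$. If $\beta\ne\alpha$, then $f$ has type $\prec p$ and $|A[f]|\lesssim\|f\|_0$. If $\beta=\alpha$, then $j\ge1$, and (10) gives $|A[f]|\lesssim e_{(i,j-1)}^{1/2}$. The contribution is at most $K(y_pR_p)^{1/2}$.

This proves (21).

### Step 3. Low derivatives at fixed $x$

We show that
$$\sup_xe_{(i,j)}\le K\qquad\text{whenever }2i+j\le8. \tag{22}$$
We use induction on $i$ and, for each $i$, on $j$. The type $(0,0)$ is covered by (19).

Every $q\prec p$ lies in this range and precedes $p$. When $S_p$ is present, the same is true of $(1,0)$ and $(i-1,j+2)$. Hence $R_p+S_p\le K$ by the induction hypothesis.

Since $|\alpha|\le8$, (5) and (17) bound the last term of (21). They also give
$$e^{-t}\Big|\int v\cdot\nabla_x\Big(\frac{|\partial^\alpha g|^2}{\Omega}\Big)dv\Big|\le Ke^{-t}\big(\|g\|_Y^2+\|g\|_Y^3\big)\le K.$$
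Thus $\partial_ty_p\le C\delta y_p+K$ at each $x$, and Gronwall's lemma closes the induction.

The auxiliary bounds of Step 2 are available when needed. The type $(0,1)$ is treated first. All types $(0,j)$ with $j\le8$ are treated before any exceptional type. Then (19) and the interpolation inequality
$$\|\langle v\rangle^6g\|_{H^4_v}\lesssim\|g\|_{H^8_v}+\|\langle v\rangle^{12}g\|_{L^2_v}$$
provide the slow function $P$.

In particular, (22) gives $\sup_xe_p\le K$ for all $|p|\le4$. By (14), $\sup_xJ\le K$.

### Step 4. All derivatives in $L^2_x$

We prove $\int y_p\,dx\le K\varepsilon^2$ by induction on $\ell=|p|\le12$. The case $\ell=0$ follows from (19).

By Step 3, the induction hypothesis and Sobolev embedding in $x$,
$$\sup_xe_q\le K\qquad\text{for }|q|\le\max(4,\ell-3).$$
In each product in $R_p$, one factor has order at most $\lfloor\ell/2\rfloor+1\le\max(4,\ell-3)$. Using the second bound in the definition of $S_p$, we conclude that
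$$R_p+S_p\le K\sum_{q\prec p}e_q.$$

Put $E_i=\int y_{(i,\ell-i)}\,dx$ for $0\le i\le\ell$, and $E_{\ell+1}=0$. Integrate (21) in $x$. The transport term is an exact $x$-divergence and disappears. For one fixed slow function $K$, we obtain
$$E_i'\le C\delta E_i+K\Big(\varepsilon^2+\sum_{i'<i}E_{i'}\Big)+Ke^{-t}(E_i+E_{i+1}).$$
Let $E=\sum_i(\delta/K)^iE_i$. Since $\delta/K$ is decreasing and at most $1$,
$$E'\le C\big(\delta+\delta^{-1}K^2e^{-t}\big)E+CK\varepsilon^2,\qquad E(0)\le C_\delta\varepsilon^2.$$
For small $\delta$, the function $K^2e^{-t}$ is integrable on $[0,\infty)$. By Gronwall's lemma, $E$ is at most $\varepsilon^2$ times a slow function, and hence so is each $E_i$.

This closes the induction. Together with (19), it gives $\|g\|_Y\le K\varepsilon$. ∎

## 7. Global existence

Let $a=\min(1,\delta/C_1)$. Suppose $0\le g_0\in C_c^\infty$ and $\|g_0\|_Y<a/(2C_2)$.

On any interval $[0,T]$ where $\|g(t)\|_Y\le ae^{t/100}$, Proposition A gives (17). Proposition B then improves the bound to $\frac a2e^{t/100}$. By continuity and Lemma 5, the solution is global. Applying Proposition A once more, with $C_2\|g_0\|_Y$ in place of $a$, we obtain
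$$\|g(t)\|_Y\le C_2\|g_0\|_Ye^{t/100},\qquad\sup_{t,x}N(g(t,x,\cdot))\le C_1C_2\|g_0\|_Y. \tag{23}$$

For general small data, approximate $g_0$ in $Y$ by nonnegative $C_c^\infty$ functions. By (15), (23) and interpolation, the solutions converge in $[\cdot]_{11}$, locally uniformly in time. The limit is a classical solution, and it satisfies (23) by lower semicontinuity. Uniqueness follows from (15).

Undoing (3) and using (6) gives part 1 of the theorem.

## 8. The scattering state

Fix $x$, write $g(t)=g(t,x,\cdot)$, and put $M_k(t)=\int|v|^kg(t)\,dv$. By (5) and (23),
$$\partial_tg=Q(g,g)+S,\qquad\int\langle v\rangle^6|S|\,dv\lesssim e^{-t/2}.$$
Hence the mass, momentum and energy of $g(t)$ converge. Let $\rho$ be the limiting mass.

If $\rho=0$, then $M_0\lesssim e^{-t/2}$. Since $M_4\lesssim e^{t/100}$, Cauchy–Schwarz gives $g(t)\to0$ in $L^1(\langle v\rangle^2dv)$.

Now assume $\rho>0$. We show that $g(t)$ converges to a Maxwellian. In this argument constants may depend on $x$ and $g$.

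**No energy escapes to infinity.** We use time-averaged moments, as in [CCL]. Write
$$\int Q(g,g)|v|^6\,dv=\tfrac12\iint\mathcal K(v,v_*)\,g(v)g(v_*)\,dv\,dv_*.$$
With $\psi=|v|^6$ and the usual notation, in cases (B) and (L) respectively,
$$\mathcal K=|z|^{-2}\int b\,(\psi'+\psi_*'-\psi-\psi_*)\,d\sigma,$$
$$\mathcal K=\Pi(z):(\nabla^2\psi+\nabla^2\psi_*)-\frac{4z\cdot(\nabla\psi-\nabla\psi_*)}{|z|^2}.$$
The function $\mathcal K$ is symmetric, homogeneous of degree four, and continuous off the diagonal. Taylor's formula gives $|\mathcal K|\lesssim(|v|+|v_*|)^4$.

Moreover $\mathcal K(v,0)=-c_0|v|^4$ with $c_0>0$. Indeed, $c_0=\int b\,(1-\cos^6\frac\theta2-\sin^6\frac\theta2)\,d\sigma$ in case (B), and $c_0=12$ in case (L). By continuity and homogeneity,
$$\mathcal K\le-c(|v|^4+|v_*|^4)+C|v|^2|v_*|^2.$$
Hence $M_6'\le-cM_0M_4+C$. Since $M_0\to\rho>0$,
$$\int_0^TM_4\,dt\lesssim1+T. \tag{24}$$

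**Entropy.** Let $G=g+e^{-t}w$ and $H(G)=\int G\log G$. By (23), $\sqrt g$ and $\sqrt G$ are bounded in $H^1$. Also $g$ and $G$ are bounded in $L^3\cap L^1(\langle v\rangle^{1/2}dv)$. So they lie in a compact subset of $L^1$. The functional $H$ is continuous on that set, by Vitali's theorem and $|s\log s|\lesssim s^2+s^{9/10}$.

The error (16), now with $\eta=e^{-t}$, satisfies $\|R\|_0\lesssim e^{-t/2}$. Also $|\log G|\lesssim1+t+\log\langle v\rangle$. Therefore
$$\tfrac d{dt}H(G)=-\mathcal D(G)+O\big((1+t)e^{-t/2}\big),$$
where $\mathcal D\ge0$ is the entropy production. It follows that $\int_0^\infty\mathcal D(G)\,dt<\infty$ and that $H(G(t))$ converges. By uniform continuity, $H(g(t))$ has the same limit.

By (24), there are times $t_n\to\infty$ at which $M_4$ is bounded and $\mathcal D(G(t_n))\to0$. Along a subsequence, $g(t_n)$ and $G(t_n)$ converge in $L^1$ and almost everywhere to some $\mathcal M$. The bound on $M_4$ shows that $\mathcal M$ has the limiting mass, momentum and energy of $g(t)$.

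With $F=\sqrt{G(v)G(v_*)}$, the entropy production satisfies, in cases (B) and (L) respectively,
$$\mathcal D(G)\ge\iiint|z|^{-2}b\,(F'-F)^2,\qquad\mathcal D(G)=2\iint|\Pi(z)(\nabla_v-\nabla_{v_*})F|^2.$$
By lower semicontinuity, the corresponding integral vanishes for $\mathcal M$. Thus $\mathcal M(v)\mathcal M(v_*)$ is constant on almost every collision sphere. For (L) this is immediate. For (B), expand in spherical harmonics and use $\int b\,(1-P_\ell(\cos\theta))\,d\sigma>0$ for each Legendre polynomial $P_\ell$ with $\ell\ge1$.

By Boltzmann's theorem, a nonzero nonnegative function in $L^1(\langle v\rangle^2dv)$ with this property is a Maxwellian (see [Vi]).

We now know that $H(g(t))\to H(\mathcal M)$. Since $\log\mathcal M$ is a combination of $1$, $v$ and $|v|^2$, we get $\int g\log(g/\mathcal M)\to0$. The Csiszár–Kullback inequality gives $g(t)\to\mathcal M$ in $L^1$. As the energies converge, the convergence holds in $L^1(\langle v\rangle^2dv)$.

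**Return to the original variables.** Restore the notation of (3). With $V=v-x$,
$$f(t,x+tv,v)=g(\tau,\,v-e^{-\tau}V,\,V).$$
By (5) and (23), this differs from $g(\tau,v,V)$ by at most $C\varepsilon e^{-\tau/2}\langle V\rangle^{-14}$. The convergence just proved, applied at $X=v$, gives part 2.

For part 3, let $\psi$ be one of $1,V_i,|V|^2$. By (4) and the conservation laws of $Q$,
$$\frac d{d\tau}\int\psi(V)\,g(\tau,v-e^{-\tau}V,V)\,dV=\int\psi(V)\big[Q(g,g)(\tau,v-e^{-\tau}V,V)-Q(g,g)(\tau,v,V)\big]dV.$$
By (5), $|\nabla_XQ(g,g)|\lesssim\|g\|_Y^2\langle V\rangle^{-7}$. For the gain term, this uses (9) with $r=\infty$ and $\langle v'\rangle\le\langle v\rangle\langle v_*\rangle$. The right-hand side is therefore $O(\varepsilon^2e^{-\tau/2})$, uniformly in $v$. Integrating in $\tau$ proves part 3 and completes the proof of the theorem. ∎
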